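\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\Ham}{\mathrm{Ham}}
\newcommand{\Fix}{\mathrm{Fix}}
\newcommand{\Map}{\mathrm{Map}}
\newcommand{\Rot}{\mathrm{Rot}}
\newcommand{\PSL}{\mathrm{PSL}_2(\C)}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ind}{ind}

\newtheorem{theo}{Theorem}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{claim}[theo]{Claim}

\title{Hamiltonian pseudo-rotations without circle actions}
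\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that, for every $n\geq 8$, the product of $n$ two-spheres carries a symplectic form which admits a smooth Hamiltonian pseudo-rotation but no non-trivial symplectic circle action. The pseudo-rotation comes from a version of the Anosov-Katok method which uses only finite cyclic groups. Circle actions are ruled out by the spin bordism classes of certain moduli spaces of holomorphic spheres.
\end{abstract}

\tableofcontents

\section{Introduction}

The purpose of this paper is to construct Hamiltonian pseudo-rotations on closed symplectic manifolds which have no circle symmetry. By a {\bf pseudo-rotation} we mean a Hamiltonian diffeomorphism with finitely many periodic points.\footnote{Stronger definitions ask for non-degeneracy of all iterates, or for the number of periodic points to equal the sum of the Betti numbers; see \cite{CGG,BSWX}. Our examples have both properties.}

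An irrational element of a Hamiltonian circle action with isolated fixed points is a pseudo-rotation. The conjugation method of Anosov and Katok \cite{AK,FK} turns such an action into pseudo-rotations with complicated dynamics. For instance, Le Roux and Seyfaddini \cite{LRS} obtained examples with finitely many ergodic measures on all toric manifolds. They describe the circle action as indispensable to the method, and point out that no pseudo-rotation was known on a manifold without one. The same observation is made by \c{C}ineli, Ginzburg and G\"urel \cite{CGG}.

Floer theory gives reasons to suspect that the circle action might be necessary. Ginzburg and G\"urel \cite{GG} showed that pseudo-rotations of $\C P^n$ share many features with true rotations. McDuff \cite{McD09} proved that a manifold with a Hamiltonian circle action is uniruled. By the work of Bai, Shelukhin, Wilkins and Xu \cite{BSWX}, which follows \cite{CGG,Sh}, a manifold with a non-degenerate pseudo-rotation having the minimal number of periodic points is also covered by holomorphic spheres. Our main result is that, nevertheless, a pseudo-rotation does not force a circle action.

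\begin{theo}\label{theo.main}
For every $n\geq 8$ there is a symplectic form $\omega$ on $M=(S^2)^n$ with the following properties.
\begin{enumerate}
\item $(M,\omega)$ admits a $C^\infty$ Hamiltonian diffeomorphism $f$ with exactly $2^n$ periodic points. They are fixed and elliptic, and all iterates of $f$ are non-degenerate.
\item Every smooth symplectic action of the circle on $(M,\omega)$ is trivial.
\end{enumerate}
\end{theo}

The second item makes no assumption on the fixed point set of the action. The map $f$ is a $C^\infty$ limit of Hamiltonian diffeomorphisms of finite order, and it can be taken arbitrarily close to the identity. Thus $\Ham(M,\omega)$ has non-trivial torsion in every $C^\infty$ neighborhood of the identity, although it contains no compact Lie group of positive dimension. The obstruction is symplectic, since $M$ has many smooth circle actions. We have not tried to minimize the dimension.

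The form $\omega$ is obtained from a product form by surgeries. Each of them uses a loop of Hamiltonian diffeomorphisms whose square is contractible and which is supported near an isotropic sphere. The surgery destroys the circle action but keeps its subgroups of odd order. This is not enough for the Anosov-Katok method, which needs elements of these groups that are close to the identity, and normally gets them for free from the circle. Here the obvious elements have large derivatives. The main dynamical difficulty is to conjugate them close to the identity, and Theorem \ref{theo.surgery} is the general result that we obtain by doing so.

Several ideas are borrowed from earlier work. Berger, Gourmelon and Helfter \cite{BGH} realize prescribed maps, in the non-conservative setting, as renormalizations of maps close to the identity. From them we take the concatenation of plugs and the use of hyperbolic maps to amplify small perturbations. We need a symplectic and quantitative statement, in which the prescribed map degenerates as the step of the plug tends to zero. Its proof uses commutators of shears, as in Berger and Turaev \cite{BT}, and an iteration of Solovay-Kitaev type. Our loops are compositions of the Hopf map with families of the kind studied by Kronheimer \cite{Kr} and by Abreu and McDuff \cite{AM}. To detect them we use a spin refinement of McDuff's Hopf invariant of a moduli space \cite{McD87}; see also Smith and Ward \cite{SW}. Only holomorphic spheres of minimal area occur, so the classical theory \cite{MS} suffices.

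\subsubsection*{Organization of the paper}
In Section \ref{sec.method} we describe the surgery, state the two key results, Propositions \ref{prop.roots} and \ref{prop.nocircle}, and deduce Theorem \ref{theo.main} from them. Section \ref{sec.prelim} contains the lemmas on plugs. Proposition \ref{prop.roots} is proved in Section \ref{sec.roots}. Proposition \ref{prop.nocircle} is proved in Section \ref{sec.nocircle}, which is independent of Sections \ref{sec.prelim} and \ref{sec.roots}.

\section{The conjugation method without a circle action}\label{sec.method}

We write $S^1=\R/\Z$. The flow of a Hamiltonian $H$ is denoted by $\phi_H^t$, and $\Ham_c$ denotes the group of compactly supported Hamiltonian diffeomorphisms.

\subsection{Twisted cylinders}\label{sec.surgery}

A neighborhood of a closed isotropic submanifold $Q$ is modelled on a bundle $T^*Q\oplus\mathcal V$, where $\mathcal V$ is Hermitian. The standard symplectic form on this bundle is multiplied by $a$ under the map $\lambda_a$ which scales $T^*Q$ by $a$ and $\mathcal V$ by $\sqrt a$. Over an open ball of $Q$ there are Darboux coordinates $z=(q,\xi,\zeta)\in\R^{2m}$ in which
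$$\lambda_a(q,\xi,\zeta)=(q,a\xi,\sqrt a\,\zeta).$$
To get them, trivialize $\mathcal V$ and absorb the connection term into $\xi$. We call these coordinate systems \emph{charts}. A \emph{tube} is a relatively compact open neighborhood $U$ of $Q$ such that $\lambda_a(U)\subset U$ for $0<a\leq1$.

Let $U$ be a tube and $I=(-3,3)$. Consider the symplectic product $Z=U\times I\times\R$, with coordinates $(u,p,\theta)$ such that $p$ generates the translations $T_t:\theta\mapsto\theta+t$. A map or a Hamiltonian on $Z$ is \emph{admissible} if its support projects into a compact subset of $U\times I$.

Let $\gamma=(\gamma_p)$ be a smooth loop in $\Ham_c(U)$, equal to the identity for $p\notin[0,1]$. Its \emph{suspension} is the unique admissible symplectomorphism of the form
$$\Gamma(u,p,\theta)=(\gamma_p(u),\,p,\,\theta+G_p(u)).$$
Suspension is multiplicative, and it turns homotopies of loops into isotopies generated by Hamiltonians independent of $\theta$. Let $\Gamma_a$ be the suspension of $\lambda_a\gamma\lambda_a^{-1}$, extended by the identity. It moves $\theta$ by $O(a)$. So, for small $a$, the map
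$$D_a=T_1\Gamma_a$$
acts freely and properly on $Z$. The \emph{twisted cylinder} $Z_a=Z/D_a$ coincides with $U\times I\times S^1$ outside a compact set.

Now let $M_0$ be a closed symplectic manifold with a Hamiltonian circle action $(R_t)$. Suppose that it contains finitely many disjoint open sets, with closures disjoint from $\Fix(R)$, which are equivariantly symplectomorphic to $Y_j\times U_j\times I\times S^1$. Here $Y_j$ is a closed symplectic manifold, $U_j$ is a tube, and the circle acts on the last factor. Given loops $\gamma_j$ in $\Ham_c(U_j)$, we replace these sets by the products of the $Y_j$ with the corresponding twisted cylinders. We say that the resulting symplectic manifold $M$ is obtained by \emph{twisting} $M_0$ along the $\gamma_j$, with parameter $a$.

\subsection{General scheme}

The next proposition replaces the small elements of the circle.

\begin{prop}\label{prop.roots}
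Suppose that $\gamma^2$ is contractible in $\Ham_c(U)$. There is $a_0>0$ with the following property. Let $0<a\leq a_0$, $r\geq1$ and $\eta>0$. For every large enough $N\equiv1 \pmod 4$ there exist $0<a'\leq a_0$ and an admissible symplectomorphism $k$ such that $h=k\,T_{1/N}\Gamma_{a'/N}\,k^{-1}$ satisfies:
\begin{enumerate}
\item $h^N=D_a$,
\item the map induced by $h^4$ on $Z_a$ is $\eta$-close to the identity in $C^r$.
\end{enumerate}
\end{prop}

\begin{theo}\label{theo.surgery}
Suppose that $\Fix(R)$ is finite and that every $\gamma_j^2$ is contractible in $\Ham_c(U_j)$. For small $a$, the twisted manifold $M$ has symplectomorphisms $f$, arbitrarily $C^\infty$-close to the identity, whose set of periodic points is $\Fix(R)$. They coincide with $R_\alpha$, for some irrational $\alpha$, outside the twisted regions.
\end{theo}

\begin{proof}
We construct integers $q_i$ and symplectomorphisms $h_i$ of $M$, starting from $q_0=1$ and $h_0=\Id$. Outside the twisted regions, $h_i=R_{1/q_i}$. In each twisted region, $h_i$ is induced by the product of $\Id_{Y_j}$ with a $q_i$-th root of $D_a$ of the form
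$$k_i\,T_{1/q_i}\Gamma_{a_i/q_i}\,k_i^{-1},$$
where $k_i$ is admissible and $a_i$ is small enough for Proposition \ref{prop.roots} to apply. In particular, $h_i$ generates an action of $\Z/q_i$ which is free in the twisted regions.

The conformally symplectic embedding $\sigma(u,p,\theta)=(\lambda_{1/q_i}u,p,\theta/q_i)$ conjugates $D_{a_i}$ to $T_{1/q_i}\Gamma_{a_i/q_i}$. Apply Proposition \ref{prop.roots} to $D_{a_i}$, with the same $N$ in all the regions. Transport the root by $k_i\sigma$ and extend it by the translation. This gives $h_{i+1}$, with $q_{i+1}=Nq_i$ and $h_{i+1}^N=h_i$. Since $k_i\sigma$ was fixed before $r$, $\eta$ and $N$, the map $h_{i+1}^4$ can be made as $C^\infty$-close to the identity as we wish.

Let $f_i=h_1^4\cdots h_i^4$ and $\alpha_i=4/q_1+\dots+4/q_i$. Then $f_i$ is a power of $h_i$, and every point of the twisted regions has minimal period $d_i$, the denominator of $\alpha_i$. Exhaust these regions by compact sets $K_i$. Having no periodic point of period less than $d_i$ in $K_i$ is an open condition satisfied by $f_i$. We choose the later steps so small that $(f_i)$ converges in $C^\infty$ to a symplectomorphism $f$ satisfying all these conditions. We also let $q_i$ grow so fast that $\alpha=\lim\alpha_i$ is irrational. Then $d_i\to\infty$, so $f$ has no periodic point in the twisted regions. Elsewhere $f=R_\alpha$.
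\end{proof}

\subsection{Pseudo-rotations on manifolds without circle actions}

\begin{prop}\label{prop.nocircle}
Let $n\geq8$. There is a product of $n$ round spheres $M_0$, with its diagonal rotation action, and there are twisting data with all $\gamma_j^2$ contractible in $\Ham_c(U_j)$, such that the following holds for all small $a$. The twisted manifold $M$ is diffeomorphic to $(S^2)^n$ and has no non-trivial symplectic circle action.
\end{prop}

\begin{proof}[Proof of Theorem \ref{theo.main}]
Apply Theorem \ref{theo.surgery} to these data. The map $f$ is close to the identity and $M$ is simply connected, so $f$ is Hamiltonian. It has $2^n$ periodic points. They are fixed, and the eigenvalues there are $e^{\pm2\pi i\alpha}$ with $\alpha$ irrational.
\end{proof}

\section{Preliminaries}\label{sec.prelim}

In this section $U$, $r$ and $\eta$ are fixed, and $\eps$ tends to $0$. All statements are meant for small $\eps$. A family of functions is \emph{bounded} if its supports lie in a fixed compact set and its derivatives of each order are bounded independently of $\eps$. Hamiltonians may be piecewise smooth in time. We put
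$$b=\eps^{1/(2r+4)},\qquad \delta_0=\eps^{2r+4}.$$

\subsection{Plugs}

Let $S$ be an admissible symplectomorphism of $Z$ which commutes with $T_\eps$, and let $w$ be a positive multiple of $\eps$. A \emph{plug of width $w$ for $S$} is an admissible symplectomorphism $\psi$ such that
\begin{itemize}
\item $\psi=\Id$ on $\{\theta\leq\eps\}$ and $\psi=S$ on $\{\theta\geq w-\eps\}$,
\item $g=\psi^{-1}T_\eps\psi$ is $\eta$-close to the identity in $C^r$.
\end{itemize}
Note that $g=T_\eps$ outside $\{0\leq\theta\leq w\}$. No bound is imposed on $\psi$ itself. The \emph{width} $|S|$ is the least width of a plug for $S$. We have
\begin{equation}\label{eq.subadd}
|S_1S_2|\leq|S_1|+|S_2|.
\end{equation}
Indeed, take $\psi_1$ on $\{\theta\leq w_1\}$ and $S_1T_{w_1}\psi_2T_{-w_1}$ on $\{\theta\geq w_1\}$. The resulting $g$ consists of $g_1$ and a translate of $g_2$, side by side.

\subsection{Preliminary lemmas}

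\subsubsection*{(a) The elementary plugs}

\begin{lemma}\label{lem.elementary}
All Hamiltonians below are assumed to be supported over a fixed compact subset of $U\times I$.
\begin{enumerate}
\item Let $b^2\leq\alpha\leq1$ and let $A_t(u,p)$ be bounded. The time-one map of $\alpha A_t(\lambda_\alpha^{-1}u,p)$ has width at most $10\alpha(1+\sup|\partial_pA|)$.
\item In a chart, let $A_t(z,p)$ have bounded derivatives of each order and be supported in $|z|\leq O(\log1/\eps)$. The time-one map of $bA_t(z/\sqrt b,p)$ has width $O(b)$.
\item Let $H_t$ be $\eps$-periodic in $\theta$, with $\|H_t\|_{C^{r+1}}\leq\eps^{r+2}$. Its time-one map has width at most $4\eps$.
\end{enumerate}
\end{lemma}

\subsubsection*{(b) The distortion lemma}

The next lemma deals with maps whose scale is too fine for Lemma \ref{lem.elementary}.

\begin{lemma}\label{lem.distortion}
Let $K_t(u,p,\vartheta)$ be bounded on $U\times I\times S^1$ and supported in $|p|\leq1$, and let $\delta_0/2\leq\delta\leq b^2$. Assume that $K$ is independent of $\vartheta$, or that $\delta\leq\delta_0$. Then the time-one map of
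\begin{equation}\label{eq.fine}
\delta K_t(\lambda_\delta^{-1}u,\,p,\,\theta/\eps)
\end{equation}
has width at most $\sqrt b$.
\end{lemma}

\subsubsection*{(c) The fourth root lemma}

\begin{lemma}\label{lem.root}
Suppose that $\gamma^2$ is contractible, let $0<\delta\leq\delta_0$, and put $h_0=T_{\eps/4}\Gamma_\delta$. There is an admissible symplectomorphism $k_0$ such that $k_0h_0^4k_0^{-1}=T_\eps$ and $k_0h_0k_0^{-1}=\Xi h_0$, where $\Xi$ is the time-one map of a Hamiltonian \eqref{eq.fine} with $K$ as in Lemma \ref{lem.distortion}.
\end{lemma}

\subsection{Proofs of the lemmas}

\subsubsection*{(a) Proof of Lemma \ref{lem.elementary}}

Let $\beta$ vanish on $(-\infty,1/4]$, equal $1$ on $[1/2,\infty)$, and take values in $[0,1]$. In each case we take for $\psi$ the time-one map of $\beta(\theta/w)H_t$, where $H_t$ is the given Hamiltonian.

In the first case, let $w$ be the largest multiple of $\eps$ allowed by the statement. The flow moves $\theta$ by less than $w/9$, so $\psi$ has the required form at both ends. In the coordinates $(\lambda_\alpha^{-1}u,p,\theta/w)$, the vector field has bounded derivatives of each order. Hence $\psi^{-1}T_\eps\psi$ is $O(\eps/w)$-close to the identity in $C^r$ in these coordinates. In the original coordinates the distance is $O(\eps\alpha^{-r-1})$, which tends to zero. The second case is the same, with the coordinates $(z/\sqrt b,p,\theta/w)$.

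In the third case take $w=4\eps$. The flow moves $\theta$ by $o(\eps)$ and the new Hamiltonian has $C^{r+1}$ norm $O(\eps)$. So $\psi$ itself is $C^r$-close to the identity. \qed

\subsubsection*{(b) Proof of Lemma \ref{lem.distortion}}

If $K$ is independent of $\vartheta$, so are all the functions constructed below, and the variable $\theta$ should be ignored. Otherwise $\delta\leq\eps$, and the vector field of \eqref{eq.fine} has bounded derivatives in the coordinates $(\lambda_\delta^{-1}u,p,\theta/\eps)$. We fix $\chi_0\in C_c^\infty(I)$ equal to $1$ on $[-2,2]$.

\medskip\noindent{\bf Step 1: reduction to a small ball.}
Subdivide time and use a partition of unity on $U$. This writes our map as a product of a bounded number of maps of the same kind, each supported in a chart. So we work in one chart.

The flow of $\pm q\cdot\xi$, run for time $\frac12\log(1/\delta)$, conjugates \eqref{eq.fine} to
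\begin{equation}\label{eq.round}
\delta K_t(z/\sqrt\delta,\,p,\,\theta/\eps).
\end{equation}
Along the way, $q$ stays bounded on the support, while $\xi$ and $\zeta$ are $O(\sqrt\delta)=O(b)$. We may therefore multiply $q\cdot\xi$ by $\chi_0(p)$ and by a fixed cut-off function of $\lambda_b^{-1}z$. By Lemma \ref{lem.elementary} and \eqref{eq.subadd}, the conjugating map and its inverse have width $O(b\log1/\eps)$. It remains to treat \eqref{eq.round}.

Call a Hamiltonian \emph{coarse} if it has the form $\delta k(z/\sqrt b,p,\theta/\eps)$ with $k$ bounded. Its time-one map has width $O(b)$. This follows from the second item of Lemma \ref{lem.elementary} if there is no dependence on $\theta$, and from the third if $\delta\leq\delta_0$.

\medskip\noindent{\bf Step 2: commutators of shears.}
Let $(x,y)\in\R^m\times\R^m$ be fixed linear Darboux coordinates, and let $\sqrt\delta\leq\varrho\leq\sqrt b$. Let $f(x,p,\vartheta)$ and $g(y)$ be bounded, with $f$ supported in $|p|\leq1$. Put
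\begin{equation}\label{eq.FG}
F=\delta f(x/\varrho,p,\theta/\eps),\qquad G=\varrho^2g(y/\varrho).
\end{equation}
For $|t|\leq1$, the map $\phi_F^t$ preserves $x$ and moves $y$ by $O(\varrho)$. Likewise $\phi_G^t$ preserves $y$ and moves $x$ by $O(\varrho)$. So the commutator $c_t=\phi_F^t\phi_G^t\phi_F^{-t}\phi_G^{-t}$ is supported in $\{|z|\leq O(\varrho),\ |p|\leq1\}$.

\begin{claim}\label{cl.commutator}
The width of $c_t$ is $O(b\log1/\eps)$.
\end{claim}

\begin{proof}
Divide $z$ and $\varrho$ by $\sqrt b$, and divide $\delta$ and all Hamiltonians by $b$. Then $\delta\leq\varrho^2\leq1$. Let $L_\mu(x,y)=(\mu x,y/\mu)$. Fix a large number $R$ and let $\mathcal Q=[-R,R]^{2m}$.

Let $\kappa:\R\to\R$ be smooth, odd, non-decreasing, constant near $\pm\infty$, and equal to the identity on $[-R,R]$. For the right choice of sign, the $|x_i|$ do not increase and the $|y_i|$ do not decrease along the flow of $\pm\sum\kappa(x_i)\kappa(y_i)$. So an orbit segment with both ends in $\mathcal Q$ stays in $\mathcal Q$, where the flow is linear. The speed is bounded. Thus we can cut off at $|z|=O(\log1/\eps)$ without changing the orbits through $\mathcal Q$ for times up to $2\log(1/\varrho)$ in either direction. Multiply also by $\chi_0(p)$, and let $P_\mu$ be the flow at time $\log(1/\mu)$, for $\varrho^2\leq\mu\leq1$. By Lemma \ref{lem.elementary}, $P_\mu^{\pm1}$ has width $O(b\log1/\eps)$.

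The map $P_\varrho$ agrees with $L_\varrho$ on the support of $c_t$. So it conjugates $c_t$ to the commutator $c_t'$ of the flows of
$$F'=\delta f(x/\varrho^2,p,\theta/\eps),\qquad G'=\varrho^2g(y).$$
Let $\chi$ be supported in $[-R,R]^m$ and equal to $1$ on $[-R/2,R/2]^m$. Define
$$\widetilde F=\big(\delta f(x,p,\theta/\eps)\chi(y)\big)\circ P_{\varrho^2}^{-1},\qquad \widetilde G=\chi(x)\chi_0(p)\,G'.$$
The first is a conjugate of a coarse Hamiltonian, and Lemma \ref{lem.elementary} applies to the second. So their flows at times $\pm t$ have width $O(b\log1/\eps)$.

By the property of orbit segments above, which the linear flow shares, $\widetilde F=\chi(\varrho^2y)F'$ on $\mathcal Q$. For large $R$ this gives $\widetilde F=F'$ along the $F'$-trajectories, for times in $[-1,1]$, issued from the support of $\widetilde G$. Similarly, $\widetilde G=G'$ along the $G'$-trajectories issued from the support of $F'$. Hence
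$$\phi^t_{\widetilde F}\phi^t_{\widetilde G}\phi^{-t}_{\widetilde F}\phi^{-t}_{\widetilde G}
=\phi^t_{F'}\phi^t_{\widetilde G}\phi^{-t}_{F'}\phi^{-t}_{\widetilde G}=c_t'.\qedhere$$
\end{proof}

\noindent{\bf Step 3: decomposition into brackets.}
Call a family of functions $H$ a \emph{symbol} if it is $\eps$-periodic in $\theta$, is supported in $\{|z|\leq O(\sqrt b),\ |p|\leq1\}$, and satisfies
$$|\partial_z^\alpha\,\partial_p^i\,(\eps\partial_\theta)^jH|\leq C_{\alpha,i,j}\,\delta\,(\sqrt\delta+|z|)^{-|\alpha|}.$$
We write $\mathcal O(\tau)$ for $\tau$ times a symbol, possibly time-dependent. The Hamiltonian \eqref{eq.round} is a symbol. The vector field of a symbol has bounded derivatives with respect to the metric $|dz|^2/(\delta+|z|^2)+dp^2+d\theta^2/\eps^2$. Therefore composing a symbol with the flow of a Hamiltonian $\mathcal O(\tau)$, $\tau\leq1$, changes it by $\mathcal O(\tau)$.

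The map $c_t$ is generated by $t(F-F\circ\phi_G^{-t})\circ\phi_F^{-st}$, $s\in[0,1]$. Expanding in the coordinates $(z/\varrho,p,\theta/\eps)$, and choosing the sign of the bracket accordingly, we see that this Hamiltonian equals
\begin{equation}\label{eq.bracket}
t^2\{F,G\}+\mathcal O(t^3).
\end{equation}
Let $\ell=\lfloor b^{-1/20}\rfloor$.

\begin{claim}\label{cl.decomposition}
Every symbol is the sum of a coarse symbol, of at most $\ell$ brackets $\{F,G\}$ with $F,G$ as in \eqref{eq.FG}, and of a remainder $\mathcal O(1/\ell)$. The coordinates $(x,y)$ are taken from a fixed finite list, and all the functions $f,g$ together form a bounded family.
\end{claim}

\begin{proof}
We treat $(p,\vartheta)$ as parameters. Let $\varrho_j=2^j\sqrt\delta$ for $0\leq j\leq J$, where $\sqrt b/2<\varrho_J\leq\sqrt b$. A dyadic partition of unity gives $H=\sum\delta k_j(z/\varrho_j)$ with $k_j$ bounded.

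Fix test functions dual to $1,z_1,\dots,z_{2m}$. Let $\Pi k$ be their linear combination with the same moments of order at most one as $k$. Put $k_0'=k_0$ and $k_{j+1}'(z)=k_{j+1}(z)+(\Pi k_j')(2z)$. The substitution $z\mapsto2z$ divides these moments by at least $4$, so the $k_j'$ are bounded. Moreover
$$H=\sum_j\delta\,(k_j'-\Pi k_j')(z/\varrho_j)+\delta\,(\Pi k_J')(z/\varrho_J),$$
and the last term is coarse.

The function $k=k_j'-\Pi k_j'$ has vanishing moments of order at most one. Applying the compactly supported Poincar\'e lemma twice, we write it as a sum of second derivatives of bounded functions. The representation of the symplectic group on $\mathrm{Sym}^2\R^{2m}$ is irreducible. Hence the operators $\Box=\sum\partial_{x_i}\partial_{y_i}$ of finitely many linear Darboux coordinate systems span all second derivatives. So $k$ is a finite sum of terms $\Box k''$ with $k''$ bounded.

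Expand $k''$ in a Fourier series in $y$, and multiply by a cut-off function of $y$. The coefficients decrease rapidly in every $C^s$ norm. By a diagonal argument, a single rapidly decreasing sequence dominates all these norms up to constants. Moving this sequence from the coefficients to the trigonometric factors, we get $k''=\sum_if_i(x)g_i(y)$ with $f_i,g_i$ bounded. Now $\delta\,\Box(f_ig_i)(z/\varrho_j)$ is, up to sign, a bracket $\{F,G\}$. We keep $\lfloor\sqrt\ell\rfloor$ terms of each series. Since $J=O(\log1/\eps)$, at most $\ell$ brackets are used, and the tails add up to $\mathcal O(1/\ell)$.
\end{proof}

\noindent{\bf Step 4: iteration.}
Let $H_t=\mathcal O(\tau)$ with $\tau\leq1$. The path $v\mapsto\phi^1_{vH}$ is generated by $\int_0^1H_t\circ\phi^t_{vH}\circ(\phi^1_{vH})^{-1}dt$. Hence
\begin{equation}\label{eq.average}
\phi_H^1\ \text{ is also generated by }\ \int_0^1H_t\,dt+\mathcal O(\tau^2).
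\end{equation}

Suppose now that $\tau\leq\ell^{-4}$. Apply Claim \ref{cl.decomposition} to $\tau^{-1}\int H_t\,dt$. Let $W$ be the product of the corresponding commutators $c_{\sqrt\tau}$ and of the time-$\tau$ map of the coarse term. By Claim \ref{cl.commutator}, $|W|=O(\ell b\log1/\eps)$. Concatenating Hamiltonians, we generate $W^{-1}\phi_H^1$ by a Hamiltonian $\mathcal O(\ell\tau)$. By \eqref{eq.bracket}, its time integral is $\mathcal O(\tau/\ell+\ell\tau^{3/2})$. So, by \eqref{eq.average}, $W^{-1}\phi_H^1$ is generated by
$$\mathcal O(\tau/\ell+\ell\tau^{3/2}+\ell^2\tau^2)=\mathcal O(\tau/\ell).$$
We repeat this with $W^{-1}\phi_H^1$ in place of $\phi^1_H$. The $C^{r+1}$ norm of a symbol is bounded by a fixed power of $1/\eps$. So, after a number of steps which depends only on $r$, the remainder satisfies the third item of Lemma \ref{lem.elementary}. Thus $|\phi_H^1|=O(\ell b\log1/\eps)$.

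Finally, the time-one map of \eqref{eq.round} is a product of $\ell^4$ maps generated by Hamiltonians $\mathcal O(\ell^{-4})$. Its width is $O(\ell^5b\log1/\eps)=o(\sqrt b)$. \qed

\subsubsection*{(c) Proof of Lemma \ref{lem.root}}

We first find a homotopy $\gamma^s$ from the constant loop to $\gamma^{-4}$, supported in $|p|\leq1$, such that the sphere $(s,p)\mapsto[\gamma^s_p,\gamma_p]$ vanishes in $\pi_2\Ham_c(U)$. Begin with a homotopy, supported in $[-1,0]$, from the constant loop to $p\mapsto\gamma_{p+1}^{-4}$. Then translate the parameter back to $[0,1]$.

Let $e_j\in\pi_2\Ham_c(U)$ be the class of $(p,p')\mapsto[\gamma_{p'}^j,\gamma_p]$ on the triangle $0\leq p\leq p'\leq1$; this map is trivial on the boundary. Our sphere represents $\pm e_{-4}$. The identity $[x^{j+1},y]=x[x^j,y]x^{-1}[x,y]$ gives $e_j=je_1$. Exchanging $p$ and $p'$ reverses the orientation and inverts the commutator $[\gamma_{p'},\gamma_p]$. So $2e_1$ is the class of this commutator on the whole square, which is the Samelson product $\langle\gamma,\gamma\rangle$. That product is bilinear and $\gamma^2$ is contractible, so $4e_1=0$.

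We now use the coordinates $(\lambda_\delta^{-1}u,p,\vartheta=\theta/\eps)$, divide Hamiltonians by $\delta$, and write $\Gamma$ for $\Gamma_\delta$. The Poisson structure becomes that of $U$ plus $\kappa=\delta/\eps$ times that of the $(p,\vartheta)$ plane, and $h_0=T_{1/4}\Gamma$. Everything below is smooth in $\kappa$ up to $\kappa=0$, hence bounded, and all the flows move $\vartheta$ by $O(\kappa)$.

Let $N_s$ be the suspension of $\gamma^s$, generated by $A_s(u,p)$. Let $\beta(\vartheta)$ vanish for $\vartheta\leq0$ and equal $1$ for $\vartheta\geq1/10$, and let $\psi_s$ be the flow of $\beta A_s$. Then $\psi_s=\Id$ for $\vartheta\leq0$ and $\psi_s=N_s$ for $\vartheta\geq1/8$. Since $N_1=\Gamma^{-4}$, we have $\psi_1h_0^4=T_1\psi_1$ on $\{-3/4\leq\vartheta\leq0\}$. Thus the restriction of $\psi_1$ to $\{-3/4\leq\vartheta\leq7/8\}$ extends to an admissible symplectomorphism $k_0$ with $k_0h_0^4=T_1k_0$.

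The map $\Xi=k_0h_0k_0^{-1}h_0^{-1}$ commutes with $T_1$. On $\{-1/4\leq\vartheta\leq3/4\}$ it is the end of the isotopy $\psi_sh_0\psi_s^{-1}h_0^{-1}$. Let $H_s$ be the admissible Hamiltonian of this isotopy. It vanishes for $\vartheta\leq0$. For $\vartheta\geq1/2$ it equals the Hamiltonian $B^1_s(u,p)$ of the loop $s\mapsto[N_s,\Gamma]$. By the choice of $\gamma^s$, this loop contracts through loops generated by Hamiltonians $B^v_s(u,p)$, $v\in[0,1]$, supported in $|p|\leq1$, with $B^0=0$. Let $\Xi^v$ be the time-one map of
$$H^v_s=v(H_s-\beta B^1_s)+\beta B^v_s.$$
Then $\Xi^0=\Id$, and every $\Xi^v$ is supported in $\{0\leq\vartheta\leq2/3\}$. The path $v\mapsto\Xi^v$ is generated by
$$K_v=\int_0^1\partial_vH^v_s\circ\phi^s_{H^v}\circ(\Xi^v)^{-1}\,ds.$$
Outside this strip $K_v$ is locally constant, hence zero by admissibility. So $K_v$ is bounded, and its periodic extension generates $\Xi$. \qed

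\section{Proof of Proposition \ref{prop.roots}}\label{sec.roots}

Let $A_t(u,p)$, supported in $|p|\leq1$, generate $\Gamma_{1/2}\Gamma_1^{-1}$. Then $\alpha A_t(\lambda_\alpha^{-1}u,p)$ generates $\Gamma_{\alpha/2}\Gamma_\alpha^{-1}$. Choose $a_0$ so that $20a_0(1+\sup|\partial_pA|)\leq1/4$ and so that $\Gamma_a$ moves $\theta$ by at most $1/8$ for $a\leq a_0$. This choice is independent of $r$ and $\eta$.

Let $\eps=4/N$, and choose $\delta=2^{-J}a$ in $[\delta_0/2,\delta_0]$. Take $h_0$, $k_0$ and $\Xi$ from Lemma \ref{lem.root}, and put
$$S=\Xi\,\Gamma_\delta\Gamma_a^{-1}.$$
The map $\Gamma_\delta\Gamma_a^{-1}$ is the product of the maps $\Gamma_{\alpha/2}\Gamma_\alpha^{-1}$ for $\alpha=2^{-j}a$, $0\leq j<J$. Apply Lemma \ref{lem.elementary} to the factors with $\alpha\geq b^2$. Apply Lemma \ref{lem.distortion} to the other factors and to $\Xi$. For large $N$ we get
$$|S|\leq1/4+O(\sqrt b\log1/\eps)\leq1/2.$$

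Let $\psi$ be a plug for $S$ of width at most $1/2$. Define $g$ to be $\psi^{-1}T_\eps\psi$ on $\{0\leq\theta\leq1/2\}$, its conjugates on the images of this strip under the powers of $D_a$, and $T_\eps$ elsewhere. Then $g$ commutes with $D_a$, and it induces a map of $Z_a$ which is as $C^r$-close to the identity as required.

Every orbit of $g$ crosses each of these strips, in order. So there is an admissible symplectomorphism $\Psi$ with $\Psi g=T_\eps\Psi$ which equals $\psi$ on $\{-3/8\leq\theta\leq7/8\}$. On $\{-1/3\leq\theta\leq-1/4\}$ we have $\Psi D_a\Psi^{-1}=SD_a$. Both sides commute with $T_\eps$, so they agree everywhere. On the other hand $(\Xi h_0)^4=T_\eps$ and $N\equiv1\pmod4$, so
$$(\Xi h_0)^N=T_\eps^{(N-1)/4}\,\Xi h_0=\Xi\,\Gamma_\delta T_1=SD_a.$$
Let $k=\Psi^{-1}k_0$ and $a'=N\delta$, which is at most $a_0$ for large $N$. Then $h=kh_0k^{-1}$ has the required form, $h^N=D_a$, and $h^4=g$. \qed

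\section{Proof of Proposition \ref{prop.nocircle}}\label{sec.nocircle}

Here is the idea. Each twist creates a moduli space of holomorphic spheres which has a circle with the non-bounding spin structure as a factor. A loop of symplectomorphisms sweeps out a family of such spheres, and this family must bound. Since the product of two non-bounding circles does not bound, we get linear constraints modulo $2$ on the loop. With enough twists, these constraints force the element of order two of any circle action to act trivially.

We identify $S^2$ with $\C P^1$ and write $-z$ for the antipode of $z$. Let $\Rot_{z,t}$ be the rotation of angle $2\pi t$ about the axis through $z$, and let $\rho_t=\Rot_{0,t}$.

\subsection{The loops}

Fix $k\geq2$ and positive numbers $a_1,\dots,a_k$. Let $X'=S^2\times(S^2)^k$, with coordinates $(z,y_1,\dots,y_k)$. We call the first factor the \emph{head} and the others the \emph{tail}. Give the tail the areas $a_j$ and the head the area $\sum a_j$. The sphere $Q=\{y_j=-z \text{ for all } j\}$ is then isotropic.

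We use the following family of complex structures $J_s$, $s\in\C^k$, on $X'$. Let
$$\cX=\big\{(s,z,([V_j:t_j])_j)\in\C^k\times\C P^1\times\bP(\mathfrak{sl}_2\oplus\C)^k:\ V_j|_z=t_js_j\Id_z\big\},$$
where $z$ is seen as a line in $\C^2$. Let $H_z$ be the Hermitian matrix equal to $1$ on $z$ and to $-1$ on $z^\perp$. The matrix $V_j-t_js_jH_z$ is nilpotent and kills $z$. Using it as a coordinate identifies all the fibers of $\cX\to\C^k$ smoothly. The fiber over $*=(1,\dots,1)$ is identified with $X'$ by taking for $y_j$ the second eigenline of $V_j$. Thus $\cX=\C^k\times X'$ smoothly, $J_*$ is the product structure, and $(X',J_s)$ is the fiber product over the head of $k$ ruled surfaces. These have the following classical description.
\begin{itemize}
\item If $s_j\neq0$, rescaling $V_j$ identifies the $j$-th surface with the product. For $s_j=e^{\pm2\pi it}$, with a fixed choice of sign, its horizontal sections are $z\mapsto\Rot_{z,t}\,y$, $y\in S^2$.
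\item If $s_j=0$, it is the second Hirzebruch surface, with negative section $y_j=-z$. In the one-parameter family, this section has normal bundle $\mathcal O(-1)^2$, the bundle of Borel subalgebras.
\end{itemize}

Let $\bS\subset\C^k$ be a smooth star-shaped hypersurface which contains $*$ and the unit circle of the last axis. Let $B'$ be a product of $k-1$ round spheres, $D'\subset B'$ a Darboux ball, and $D^2$ a disc. Take a circle $C$ in the interior of $D'\times D^2$, framed so that its induced spin structure is non-bounding. Let
$$s:B'\times D^2\to\bS$$
be its Pontryagin-Thom map. It equals $*$ away from $C$, and we arrange that it is a trivial fibration with fiber $C$ near the unit circle of the last axis. It represents the generator of $\pi_{2k}(S^{2k-1})=\Z_2$.

\begin{lemma}\label{lem.loop}
Let $U'\subset X'$ be a tube around $Q$, and let $U=U'\times D'$. There is a loop $\gamma$ in $\Ham_c(U)$, with $\gamma^2$ contractible, such that the symplectic fibration over $(D^2,\partial D^2)$ defined by $\gamma$ has the following model. Its total space is $X'\times B'\times D^2$. The form on the fiber over $d\in D^2$ tames an almost complex structure for which the projection to $B'$ is holomorphic, with fibers $(X',J_{s(b,d)})$, $b\in B'$. For $d$ near $\partial D^2$, both structures are the product ones.
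\end{lemma}

\begin{proof}
Let $\Omega$ be the sum, with weights $a_j$, of the pull-backs to $\cX$ of the Fubini-Study forms of the factors $\bP(\mathfrak{sl}_2\oplus\C)$. A non-zero $V_j$ determines $z$. So $\Omega$ is K\"ahler on the fibers, except along the sphere $\{s=0,\ V_j=0\text{ for all }j\}$.

The group $SU(2)$ acts on the fibers. Its moment map $\mu$ is, up to a constant factor, a combination of the matrices $[V_j,V_j^*]$ with positive coefficients. For $s=0$ these equal $|V_j|^2H_z$, so there $\mu$ vanishes exactly on the degenerate sphere. The form $\Omega_*$ on the fiber over $*$ is cohomologous to the product form, and the segment between them consists of invariant K\"ahler forms. By Moser's argument we identify the two equivariantly. The zero set of $\mu$ in this fiber is then $Q$, by the equality case of the triangle inequality in $\R^3$.

Symplectic parallel transport preserves $\mu$. So transport along the rays of $\C^k$ trivializes $\{\mu\neq0\}$. The homotopy formula gives $\Omega=\Omega_0+d\alpha$ on this set, where $\Omega_0$ is pulled back from the central fiber and $\alpha$ vanishes on the fibers. Replace $\Omega$ by $\Omega-d(\chi(|\mu|)\alpha)$, where $\chi$ vanishes near $0$ and equals $1$ outside a small interval. This does not change the forms on the fibers, and the holonomy over $\bS$ is now compactly supported in $U'$. Since $H^1_c(U')=0$, the structure group of $\cX|_{\bS}$ reduces to $\Ham_c(U')$.

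Conjugating the clutching map and a connection by $\lambda_c$ gives an isomorphic symplectic fibration, with a coupling form $\Omega^c$ whose curvature is $O(c)$. For small $c$, the closed form $s^*\Omega^c+\omega_{B'}$ is symplectic on each $X'\times B'\times\{d\}$. It tames the structure given by $J_s$ on vertical vectors and by that of $B'$ on horizontal ones.

We have obtained a symplectic fibration over $D^2$, trivialized near the boundary, with holonomy supported in $U$. It defines a class $[\gamma]\in\pi_1\Ham_c(U)$. The construction is additive in $s$. If $c$ is small enough it also applies along a fixed null-homotopy of $s+s$ supported in $D'\times D^2$. Hence $\gamma^2$ is contractible. In a collar of $\partial D^2$ we pass from $\Omega_*$ to the product form along the segment above.
\end{proof}

\subsection{The manifold and its spheres of minimal area}

Number the factors of $M_0=(S^2)^n$ from $0$ to $n-1$. Factor $0$ has area $2L$, where $L$ is a large integer. Factor $1$ has area $3$, factor $2$ has area $2$, and all others have area $1$. Let $F_i$ be the homology class of the $i$-th factor and $(x_i)$ the dual basis. Let $X$ be the product of the factors $1,\dots,n-1$. We use one twist for each row of the table.
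\begin{center}
\begin{tabular}{c|c|c|c|c}
row & head & tail & base & class $E$\\ \hline
$1$ & $2$ & $3,4$ & $0,6$ & $F_2-F_3$\\
$2$ & $2$ & $5,6$ & $0,7$ & $F_2-F_5$\\
$3$ & $1$ & $3,4,5$ & $0,6,7$ & $F_1-F_3-F_4$\\
$4$ & $1$ & $2,6$ & $0,3$ & $F_1-F_2$\\
$i$, for $8\leq i<n$ & $2$ & $i,4$ & $0,6$ & $F_2-F_i$
\end{tabular}
\end{center}
For each row we write $X=X'\times B'\times Y$. Here $X'$ consists of the head and the tail, $B'$ consists of the base factors other than $0$, and $Y$ consists of the remaining factors. Lemma \ref{lem.loop}, applied with a small tube, gives $U_j$ and $\gamma_j$ for row $j$. Every class $E$ has area $1$.

Let $K$ generate the diagonal rotation of $X$, and let $(p_0,\theta)$, $|p_0|\leq L$, be cylindrical coordinates on factor $0$. The map
$$(x,p,\theta)\mapsto(\rho_\theta x,\,p-K(x),\,\theta)$$
is an equivariant symplectic embedding of $X\times(-c,c)\times S^1$ into $M_0$, where the circle acts on the last factor of the source. Here $c$ is fixed so that $(-c,c)$ contains one translate of $I$ for each row, all disjoint, and $L$ is much larger than $c$. We twist along $\gamma_j$ over the $j$-th translate. This defines $(M,\omega)$.

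Choose a function $\beta$ equal to $1$ on $[-c,c]$, supported in $[-L/2,L/2]$, with $|\beta'K|<1$. Define $P$ on $M_0$ by $p_0=P-\beta(P)K$. Then $(P,\theta):M_0\to S^2$ is a trivial fibration with symplectic fibers $X$, and $P=p$ in the regions to be twisted. In a twisted cylinder, replace $\theta$ by a function $\theta'$ with $\partial_\theta\theta'>0$ and $\theta'\circ D_a=\theta'+1$, equal to $\theta$ outside the support of $\Gamma_a$. This exhibits $M$ as a symplectic fibration over $S^2$ with clutching class $\prod[\gamma_j]$. The point where $K$ is maximal gives a section of area $2L$ which avoids the twists. So $[\omega]$ is integral.

Symplectic fibrations over $S^2$ are classified by their clutching classes. We may therefore identify ours with the fibration which is given by the models of Lemma \ref{lem.loop}, multiplied by $Y$, over disjoint discs $D_j$, and by the product elsewhere. In particular $M$ is diffeomorphic to $(S^2)^n$, and we use these coordinates from now on. Extend the fiberwise almost complex structures to a tame structure $J$ on $M$, using the $\omega$-orthogonal complements of the fibers. The projection to factor $0$ is holomorphic. Since $J$ is homotopic to the product structure, $c_1(M)=2\sum x_i$.

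Fix a row, with tail of length $k$. Let $\cB$ be the space of smooth maps $S^2\to M$ in the class $E$, and let $\cM\subset\cB$ consist of the $J$-holomorphic ones. The Cauchy-Riemann operators on the pull-backs of $TM$ define a complex index bundle $\ind$ on $\cB$. A spin structure on $\ind$ induces spin structures on all regular moduli spaces in this class, with or without parameters, compatibly with boundaries.

\begin{lemma}\label{lem.moduli}
The space $\cM$ is regular, and $\cM=C\times\cN$ with $\cN=\PSL\times S^1\times S^2\times Y$. The curve with parameters $(g,t,y,y')\in\cN$ has head, tail and $Y$ components
\begin{equation}\label{eq.curve}
\zeta\mapsto\big(g\zeta;\ -g\zeta,\dots,-g\zeta,\ \Rot_{g\zeta,t}\,y;\ y'\big).
\end{equation}
Its base component is constant and lies in $D'\times D^2$. Every spin structure on $\ind$ induces the non-bounding spin structure on the factor $C$.
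\end{lemma}

\begin{proof}
A curve in the class $E$ lies in a fiber of the projection to factor $0$. Since $E$ has a negative coordinate, this fiber is over some $D_j$. The projections of the curve to the factors $B'$ and $Y$ of row $j$ are holomorphic, so its degrees on them are non-negative. No class $E$ has positive degree on a base factor. Hence the projection to $B'$ is constant, and the projection to $X'$ is $J_s$-holomorphic for some $s$. The negative coordinates of $E$ must all belong to the tail of row $j$. The degree on the head of row $j$ must be positive, since the fibers over the head are products. The table shows that $j$ is our row.

The curve is thus a section over the head. It projects to the negative section in the first $k-1$ ruled surfaces, which forces $s_1=\dots=s_{k-1}=0$. In the last surface it is horizontal. This gives the description of $\cM$.

The normal bundle of such a section in $\cX$ is $\mathcal O(-1)^{2k-2}\oplus\mathcal O^2$. So the moduli space with parameters in $\C^k$ is regular, and it is a bundle over the last axis. The map $s$ is transverse to this axis. The structure $J$ is block triangular, and the base components of any element in the kernel of the linearized operator are constant. This kernel is therefore the tangent space of $\cM$. Its dimension is $10+\dim Y=2n+2c_1(E)$, which proves regularity. The same holds as the off-diagonal blocks of $J$ are scaled to zero, so we may ignore them when computing spin structures.

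Let $\ind'$ be the index bundle for the target $X'\times Y$, and let $B$ be the product of the base factors. The space $\cN$ is the moduli space with parameters in $\bS$, so $T\cN=\ind'\oplus T\bS$ stably. Also $\ind=\ind'\oplus TB$. The stable isomorphism $TC\oplus T\cN=\ind$ comes from $TC\oplus s^*T\bS=TB$. Along $C$ only the base component varies, and it stays in a contractible set. So the induced spin structure on $C$ is the one given by its framing.
\end{proof}

\subsection{Constraints on loops}

Recall that $\pi_1\Map_d(S^2,S^2)=\Z/2d$, generated by the Hopf class in $\pi_3(S^2)$; see \cite{Hu}. For $d=1$ the generator is $(\rho_t)$. Reducing modulo $2$ in each coordinate, we associate to a loop $(c_t)$ of maps $S^2\to M$ a class $e(c_t)\in H_2(M;\Z_2)$. It depends only on the class of the loop in the first homology of the mapping space modulo $2$. Since $d^2\equiv d$, we have $e(c\circ\rho_t)=[c]$.

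Let $(\varphi_t)$ be a smooth loop of symplectomorphisms of $M$ with $\varphi_0=\Id$. Define
$$\Delta[c]=e(\varphi_t\circ c).$$
Let $\mathcal P\to S^2$ be the bundle with fiber $M$ clutched by $\varphi$, and let $u$ be the generator of the cohomology of the base. The classes $x_i$ extend to classes $\tilde x_i$ on $\mathcal P$. The description of the Hopf invariant by a cup square gives
\begin{equation}\label{eq.square}
\tilde x_i^2=u\cdot\Delta^*x_i\quad\text{in }H^4(\mathcal P;\Z_2).
\end{equation}
In particular $\Delta$ is a linear endomorphism of $H_2(M;\Z_2)$. We denote its diagonal entries in the basis $(F_i)$ by $\Delta_i$.

For $\nu\in\{0,1\}$, the loop $\hat\varphi_t(c)=\varphi_t\circ c\circ\rho_{\nu t}^{-1}$ acts on $\cB$ and, since tame structures form a contractible space, on $\ind$. Its \emph{parity} with respect to a spin structure on $\ind$ is $0$ if it lifts to a closed loop of automorphisms of that structure, and $1$ otherwise.

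\begin{lemma}\label{lem.parity}
The bundle $\ind$ admits spin structures. If the orbits of $\hat\varphi$ vanish in $H_1(\cB;\Z_2)$, then the parity of $\hat\varphi$ with respect to any of them is $\tr\Delta+k\nu$.
\end{lemma}

\begin{proof}
By \eqref{eq.square} and $u^2=0$, the only Steenrod square of positive degree which can act non-trivially on $\mathcal P$ is $Sq^2$. Its values in top degree show that the total Wu class is $1+(\tr\Delta)u$. So the vertical tangent bundle $V$ of $\mathcal P$ satisfies $c_1(V)\equiv(\tr\Delta)u$ and $c_2(V)\equiv0$ modulo $2$.

Let $\widehat\cB\to S^2$ be the bundle clutched by $\hat\varphi$. The universal domain $\pi:\mathcal C\to\widehat\cB$ is pulled back from the sphere bundle clutched by $\rho_{\nu t}$. Its cohomology is generated over that of $\widehat\cB$ by a class $\xi$ with $\xi^2=\nu u\xi$, and $c_1(T_\pi)=2\xi-\nu u$. Pull $V$ back to $\mathcal C$ by evaluation, and write $c_1(V)=d\xi+v$, where $d=c_1(E)=2(2-k)$ and $v\in H^2(\widehat\cB)$. The families index theorem gives
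$$c_1(\ind)=\pi_*\Big(\tfrac12c_1(V)\big(c_1(V)+c_1(T_\pi)\big)-c_2(V)\Big)
=\tfrac{d(d+1)}2\,\nu u+(d+1)v-\pi_*c_2(V).$$
The outer equality holds over $\Z$, because the universal base $\Map_d(S^2,BU)\times_{S^1}ES^1$ is simply connected and so has no torsion in $H^2$. Modulo $2$ we get $c_1(\ind)\equiv(\tr\Delta+k\nu)u$.

This class vanishes on the fiber $\cB$, so spin structures exist. For each of them, $w_2(\ind)$ on $\widehat\cB$ equals the parity times $u$. By the Wang sequence, $u\neq0$ modulo $2$ when the orbits vanish in $H_1(\cB;\Z_2)$.
\end{proof}

\begin{lemma}\label{lem.constraints}
Every loop of symplectomorphisms of $M$ satisfies the following.
\begin{enumerate}
\item $\Delta F_i=\Delta_iF_i$ for $i\geq3$.
\item For each row, $\Delta E$ lies in the span of $E$ and $F_l$, where $l$ is the last index of the tail.
\item If all the $F_i$ which occur in $E$ satisfy $\Delta F_i=\nu F_i$ for one $\nu$, then the sum of the $\Delta_i$ over the base of that row is zero.
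\end{enumerate}
\end{lemma}

\begin{proof}
Extend the loop $(\varphi_t)_*J$ to a generic disc of tame almost complex structures. Since $[\omega]$ is integral, spheres of area $1$ are simple and cannot bubble. So the moduli spaces over this disc which appear below are manifolds, compact up to reparametrization \cite{MS}.

For the first item, take a point $x\in M$ which lies over none of the $D_j$. There is exactly one $J$-sphere $c$ in the class $F_i$ through $x$, and it is cut out transversely. Extend the loop $\varphi_t(x)$ over the disc. The spheres in the class $F_i$ through the corresponding points form a compact surface bounded by the loop $\varphi_t\circ c$. On the component with boundary we can choose parametrizations continuously. Hence $\varphi_t\circ c\circ\rho_{\nu t}$ bounds for some $\nu$, and $\Delta F_i=\nu F_i$.

Now fix a row, and let $\nu$ be the coefficient of the head in $\Delta E$.

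\medskip\noindent{\bf Step 1: a surface which bounds.}
Let $\cW$ be the moduli space of parametrized spheres in the class $E$ over the disc. We identify $\partial\cW$ with $S^1\times C\times\cN$ by means of $\hat\varphi$. A spin structure $\sigma$ on $\ind$ makes $\cW$ a spin manifold. The spin structure on $\partial\cW$ is a product. It is non-bounding on $C$, and its class on $S^1$, in $\Omega_1^{\rm spin}=\Z_2$, is the parity of $\hat\varphi$.

Let $h:\Map_0(S^2,S^2)\to S^1$ induce an isomorphism on $\pi_1$. Write $c_z$, $c_l$ and $c_Y$ for the components of $c\in\cB$ along the head, factor $l$ and $Y$. Define
$$\Phi(c)=\big((c_z(0),c_z(1),c_z(\infty)),\ h(c_l),\ c_l(0),\ c_Y(0)\big)\in(S^2)^3\times S^1\times S^2\times Y.$$
Let $\mathcal T$ be the open subset of the target where the first three points are distinct. On the set of all parametrizations of a compact family of spheres, $\Phi$ is proper over $\mathcal T$. This follows from equicontinuity, since the three marked points cannot approach each other. We perturb $\Phi$ slightly when smoothness or transversality is needed. The preimage in $\cW$ of a point of $\mathcal T$ is a compact spin $3$-manifold. So the preimage in $\partial\cW$ is zero in $\Omega_2^{\rm spin}$.

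Contract the constant base components of the curves of $\cM$ to a point. This deforms $\Phi|_{\partial\cW}$, properly over $\mathcal T$, to a map independent of $C$, that is, to a loop of maps $\Phi_t$ defined on $\cN$. Let $\Lambda\subset S^1\times\cN$ be the preimage of a point under it. Then $[C]\cdot[\Lambda]=0$ in $\Omega_2^{\rm spin}$. The square of the non-bounding circle is non-zero. We conclude that
\begin{equation}\label{eq.Lambda}
[\Lambda]=0\ \text{ in }\Omega_1^{\rm spin},\quad\text{for every }\sigma.
\end{equation}
Changing $\sigma$ by a class in $H^1(\cB;\Z_2)$ changes $[\Lambda]$ by the value of that class on $\Lambda$. So $\Lambda$ also vanishes in $H_1(\cB;\Z_2)$.

\medskip\noindent{\bf Step 2: computation of $\Lambda$.}
The map $(t,\zeta)\mapsto\Rot_{\zeta,t}\,y$ factors through the unit quaternions, where it is the Hopf map. So $h(c_l)$ has degree $\pm1$ on the circle factor of $\cN$, and after a homotopy and a choice of sign we may assume that it equals $t$. By \eqref{eq.curve},
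$$\Phi_0(g,t,y,y')=\big((g0,g1,g\infty),\ t,\ \Rot_{g0,t}\,y,\ y'\big)$$
is a diffeomorphism from $\cN$ to $\mathcal T$. We compute the preimage of $\Phi_0(n_0)$, where $n_0=(\Id,0,0,y_0')$. For the constant loop $\Phi_0$ it would be $S^1\times\{n_0\}$. This is an orbit of $\hat\varphi$, and its spin class is the parity.

The loop $\Phi_t$ is properly homotopic to a concatenation of loops, in each of which only one component moves. We count the triple as one component, and each sphere of $Y$ separately. For such a loop the preimage lies in the corresponding factor of $\cN$ through $n_0$. The resulting changes in the homology class and in the spin class add up, and they are as follows.
\begin{itemize}
\item \emph{The triple.} The head component of $\varphi_t\circ n_0$ is homotopic to $\rho_{\nu t}$, by the choice of $\nu$. So our loop is properly homotopic to conjugation by $\rho_{\nu t}$ on $\PSL$. This fixes $\Id$, with weights $\nu,0,-\nu$. Neither class changes.
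\item \emph{Factor $l$, or a sphere of $Y$.} If its index is $i$, we get a loop in $\Map_1(S^2,S^2)$ homotopic to $\rho_{\Delta_it}$. The homology class does not change. The framing turns $\Delta_i$ times, so the spin class changes by $\Delta_i$.
\item \emph{The component $h$.} It winds some number $d$ of times, and $d\equiv x_l(\Delta E)$ modulo $2$. The homology class changes by $d$ times the circle factor of $\cN$. The spin class changes by a multiple of $d$.
\end{itemize}
The circle factor of $\cN$ has $e=F_l$, and an orbit of $\hat\varphi$ has $e=\Delta E+\nu E$. Since $\Lambda$ vanishes in $H_1(\cB;\Z_2)$, we get $\Delta E=\nu E+dF_l$. This is the second item.

Under the hypothesis of the third item, $d$ is even and the orbits vanish in $H_1(\cB;\Z_2)$. By \eqref{eq.Lambda} and Lemma \ref{lem.parity},
$$0=\tr\Delta+k\nu+\Delta_l+\sum_{i\in Y}\Delta_i.$$
The $k$ indices which occur in $E$ contribute $k\nu$ to the trace. What remains is the sum over the base.
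\end{proof}

\subsection{From loops to Proposition \ref{prop.nocircle}}

We first show that $\Delta^2=0$ for every loop. Apply the first two items of Lemma \ref{lem.constraints}. Rows $1$ and $2$ put $\Delta F_2$ in the span of $F_2,F_3,F_4$ and in that of $F_2,F_5,F_6$. So $\Delta F_2=\Delta_2F_2$. In the same way, rows $3$ and $4$ give $\Delta F_1=\Delta_1F_1$. The second item now says that the $F_i$ occurring in any one class $E$ have the same eigenvalue. Therefore
$$\Delta_1=\dots=\Delta_5=\Delta_i\qquad(8\leq i<n).$$
The third item then applies to every row. Rows $1$ to $4$ give
$$\Delta_0+\Delta_6=\Delta_0+\Delta_7=\Delta_0+\Delta_6+\Delta_7=\Delta_0+\Delta_3=0.$$
So all the $\Delta_i$ vanish. Thus $\Delta F_i=0$ for $i\geq1$, and $\Delta F_0$ is a combination of these classes. Hence $\Delta^2=0$.

Suppose that $(\varphi_t)$ is a non-trivial symplectic circle action on $M$. Dividing by its kernel, we may assume that it is effective. It is Hamiltonian, since $M$ is simply connected. Given two fixed points, the orbit of a path between them is a sphere $c$ with $\varphi_t\circ c=c\circ\rho_t$. So $\Delta[c]=[c]$, and $\Delta^2=0$ gives $[c]=0$ modulo $2$.

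Lift the action to line bundles $L_i$ with $c_1(L_i)=x_i$, so that all the weights at one fixed point are zero. The weights of $L_i$ at the two poles of $c$ differ by $\pm x_i(c)$, which is even. So the weights are even at every fixed point.

Consider the involution $\iota=\varphi_{1/2}\neq\Id$. Each component of its fixed set is a closed invariant symplectic submanifold, so it contains a fixed point of the circle. Hence $\iota$ acts trivially on $L_i$ over $\Fix(\iota)$, and $L_i$ descends to $M/\iota$. The projection to $M/\iota$ kills the fundamental class modulo $2$, because $\iota$ exchanges the top simplices of an invariant triangulation in pairs. So $\int_Mx_0\cdots x_{n-1}$ is even. But this integral equals $1$. This contradiction proves Proposition \ref{prop.nocircle}, and completes the proof of Theorem \ref{theo.main}. \qed

\end{document}
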